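\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{introthm}{Theorem}

\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title{Algebraization of singular affinoid spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Elkik's algebraization theorem to singular generic fibres. Over a complete non-archimedean field of any characteristic, a flat affine formal scheme topologically of finite type is algebraizable if and only if all but finitely many completed local rings of its generic fibre are algebraic. In characteristic zero the criterion holds for all holonomic singularities, and in particular for Koszul free divisors.
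\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article is about the problem of deciding which affinoid spaces come from algebraic varieties. Let $k$ be a complete non-archimedean field with valuation ring $k^\circ$, and let $\varpi\in k$ satisfy $0<|\varpi|<1$. A flat quotient $\mathcal{A}$ of $k^\circ\langle x_1,\dots,x_n\rangle$ is \emph{algebraizable} if it is the $\varpi$-adic completion of a finitely presented $k^\circ$-algebra.

R. Elkik \cite{elkik} proved that this is the case when $A=\mathcal{A}[1/\varpi]$ is smooth; see \cite{temkin17}, Theorem 3.1.3, for arbitrary $k$. Her theorem is the usual way of reducing local questions on smooth rigid spaces to algebraic geometry. An extension to pairs with a normal crossing divisor was suggested by M. Temkin \cite{temkin08} and taken up by D. Trushin \cite{trushin}. For singular $A$ the statement is false. O. Gabber and B. Zavyalov \cite{gz} found a substitute, which algebraizes a geometrically reduced affinoid in one direction only.

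The standard counterexamples, which go back to H. Whitney \cite{whitney}, fail for a local reason: some completed local ring of $A$ does not occur on any scheme of finite type over $k$. Where it does occur, we call $A$ \emph{algebraic} at the point. As far as we know, it has remained open whether there is also a global obstruction. Our aim is to show that there is none. We allow $A$ to carry a finite family of ideals $\fa$, and we make no assumption of reducedness or on the characteristic.

\begin{introthm}\label{main}
The following are equivalent:
\begin{enumerate}
\item $(\mathcal{A},\fa)$ is algebraizable;
\item $(A,\fa)$ is algebraic at every maximal ideal;
\item $(A,\fa)$ is algebraic at all but finitely many maximal ideals.
\end{enumerate}
\end{introthm}

The local algebraic models at different points are not assumed to be related. Whitney's example shows that the finite set in (3) cannot be replaced by a curve.

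The paper is arranged as follows. Section 2 fixes the terminology and lists the approximation theorems that we use. In Section 3 we prove that the logarithmic vector fields which can be integrated on an \'etale open set are spanned by those which can be integrated globally. This is immediate in characteristic zero, and it is the main difficulty in characteristic $p$. In Section 4 we deduce Theorem \ref{main} from an embedded version:

\begin{introthm}\label{embedded}
Let $J=(J_i)$ be a finite family of ideals of $T=k\langle x_1,\dots,x_n\rangle$ such that $(T,J)$ is algebraic at all but finitely many maximal ideals, and let $\varepsilon>0$. Then there are an automorphism $\varphi$ of $T$ with $|\varphi(x_a)-x_a|<\varepsilon$ for all $a$, an \'etale $k[x]$-algebra $E_0$ and a $k[x]$-homomorphism $E_0\to T$ such that every $\varphi^{-1}(J_i)$ is extended from $E_0$.
\end{introthm}

The last section contains applications, among them the following:

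\begin{introthm}\label{holonomic}
If $k$ has characteristic zero and $(A,\fa)$ is holonomic, then $(\mathcal{A},\fa)$ is algebraizable.
\end{introthm}

The method combines two older ideas. The first is to write an analytic space as the pullback of an algebraic one by means of Popescu's theorem, which L. Lempert \cite{lempert} used for algebraic approximation on Stein spaces. The second is J. Damon's principle \cite{damon} that a map is finitely determined if it is transverse to the logarithmic vector fields of the target outside a point. The role of the finite exceptional set is the same as in M. Artin's theorem on isolated singularities \cite{artin}.

\section{Basic notions}

We write $T=k\langle x_1,\dots,x_n\rangle$, with its Gauss norm, and $T^\circ=k^\circ\langle x_1,\dots,x_n\rangle$. The ring $T$ is a noetherian Jacobson domain and its ideals are closed, as are the submodules of $T^c$. Its maximal ideals have finite codimension, and its completed local rings are completed local rings of $k[x]$; see \cite{bgr}. It is excellent \cite{kiehl}. Since $k[x]$ is excellent and $T_\m\to\widehat T_\m$ is faithfully flat for all $\m$, the homomorphism $k[x]\to T$ is regular.

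\begin{Definition}
A \emph{marking} of a ring is a finite family $\fa=(\fa_i)$ of ideals. A marked affinoid algebra $(A,\fa)$ is \emph{algebraic} at a maximal ideal $\m$ if there are a marked $k$-algebra $(B,\fb)$ of finite type, a maximal ideal $\n\subset B$ and an isomorphism of $k$-algebras $\widehat B_\n\cong\widehat A_\m$ which takes $\fb_i\widehat B_\n$ to $\fa_i\widehat A_\m$ for all $i$.
\end{Definition}

\begin{Definition}
A \emph{model} of $A$ is a $k^\circ$-flat quotient $\mathcal{A}$ of some $T^\circ$ with $\mathcal{A}[1/\varpi]=A$. The pair $(\mathcal{A},\fa)$ is \emph{algebraizable} if there are a finitely presented $k^\circ$-algebra $\mathcal{B}$, a marking $\fb$ of $\mathcal{B}[1/\varpi]$ and an isomorphism of the $\varpi$-adic completion $\widehat{\mathcal{B}}$ with $\mathcal{A}$ such that $\fb_iA=\fa_i$ for all $i$.
\end{Definition}

\begin{Example}\emph{(cf.\ \cite{whitney})}
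Let $\gamma\in k\langle t\rangle$ be transcendental over $k(t)$. The surface
$$xy(x-y)(x-ty)(x-\gamma(t)y)=0$$
is smooth outside a curve. It is not algebraic at a general point of the $t$-axis. Otherwise the cross-ratios $t$ and $\gamma(t)$ of its five sheets would both be algebraic over the function field of a curve.
\end{Example}

We need Popescu's theorem and two of its consequences.

\begin{Theorem}\label{popescu}\emph{(\cite{popescu}; \cite{stacks}, Tags 07GC, 07CI, 07QZ, 0AH5)}
\begin{enumerate}
\item If $R\to R'$ is a regular homomorphism of noetherian rings, then $R'$ is a filtered colimit of $R$-algebras which are \'etale over polynomial rings over $R$.
\item Let $(R,\m)$ be an excellent local ring. A solution in $\widehat R$ of a finite system of polynomial equations over $R$ is congruent, modulo any given power of $\m$, to a solution in an \'etale neighbourhood of $\m$ with the same residue field.
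\item Let $R$ be excellent and let $I\subset R$ be an ideal. A solution of such a system in the $I$-adic completion is congruent, modulo any given power of $I$, to a solution in the henselization of $(R,I)$.
\end{enumerate}
\end{Theorem}

\section{Flows of logarithmic vector fields}

In this section $k$ may be any field, $W$ is a domain of finite type over $k$, and $\mathcal{J}=(\mathcal{J}_i)$ is a marking of $W$.

\subsection{Flows and their denominators}

\begin{Definition}
Let $U$ be a localization of an \'etale $W$-algebra. A \emph{flow} on $U$ is a $k$-algebra homomorphism $\Phi\colon U\to U[[t]]$ such that $\Phi\equiv\id$ modulo $t$ and $\Phi(\mathcal{J}_iU)\subset(\mathcal{J}_iU)[[t]]$ for all $i$. For $m\ge1$, we denote by $D_m(U)$ the set of $\delta\in\Der_k(U)$ for which there is a flow congruent to $\id+t^m\delta$ modulo $t^{m+1}$.
\end{Definition}

A flow extends to a continuous $k[[t]]$-automorphism of $U[[t]]$ which maps each $(\mathcal{J}_iU)[[t]]$ onto itself. So the flows form a group, and $D_m(U)$ is an additive group. The substitution $t\mapsto at$ shows that
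\begin{equation}\label{scaling}
a^mD_m(U)\subset D_m(U)\qquad\text{for all }a\in U.
\end{equation}
In particular $D_1(U)$ is a $U$-module. Flows extend uniquely along \'etale maps.

Write $W=k[z_1,\dots,z_N]/(g)$, where $g$ is a vector of polynomials, and let $F_i$ be a column of polynomials generating $\mathcal{J}_i$. A flow on $U$ is given by a vector $Z=\Phi(z)$ over $U[[t]]$ for which there are matrices $M_i$ over $U[[t]]$ with
\begin{equation}\label{floweq}
g(Z)=0,\qquad F_i(Z)=M_iF_i(z),\qquad Z(0)=z,\qquad M_i(0)=1.
\end{equation}
The next lemma, a form of Eisenstein's theorem, will serve both to clear denominators and to obtain convergence.

\begin{Lemma}\label{eisenstein}
Let $U$ be essentially of finite type over $k$, let $t=(t_1,\dots,t_r)$ and let $m\ge1$. Let $y$ be a solution in $U[[t]]$ of a finite system of polynomial equations over $U$. Then there is a solution $y'\equiv y$ modulo $(t)^{m+1}$ with the following property. If $\Lambda$ is a domain, $S\subset\Lambda\setminus\{0\}$ is a multiplicative set and $U\to S^{-1}\Lambda$ is a homomorphism, then for some $h\in S$ the image of $y'(ht)-y'(0)$ has coefficients in $\Lambda$.
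\end{Lemma}

\begin{proof}
By Theorem \ref{popescu}(3) we may take $y'$ in an \'etale $U[t]$-algebra $U'$ with $U'/(t)=U$. Present $U'$ by variables $v=(v_1,\dots,v_s)$ and $s$ equations with invertible Jacobian. Translate $v$ so that it vanishes at $t=0$, and multiply the equations by the inverse of the Jacobian matrix at the origin. They become
$$v=Bt+H(t,v),$$
where $B$ is a matrix over $U$ and the entries of $H$ lie in $(t,v)^2$.

Let $h\in S$ clear the denominators of the images of $B$ and $H$. The substitution $t=h^2t'$, $v=hv'$ gives
$$v'=hBt'+h^{-1}H(h^2t',hv'),$$
which has coefficients in $\Lambda$. Solving recursively, we see that $v(h^2t)$ has coefficients in $\Lambda$. The entries of $y'-y'(0)$ are polynomials in $t$ and $v(t)$ without constant term. One more rescaling of $t$ clears the denominators of these polynomials.
\end{proof}

\begin{Corollary}\label{denominators}
Let $\p\subset W$ be a prime and let $\delta\in D_m(W_\p)$. Then $h^m\delta\in D_m(W)$ for some $h\in W\setminus\p$.
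\end{Corollary}

\begin{proof}
Apply Lemma \ref{eisenstein} to a solution $(Z,M_i)$ of \eqref{floweq} over $W_\p$, with $\Lambda=W$ and $S=W\setminus\p$. Then $(Z'(ht),M_i'(ht))$ solves \eqref{floweq} over $W$, and $Z'(ht)\equiv z+t^mh^m\delta(z)$ modulo $t^{m+1}$.
\end{proof}

\subsection{\'Etale descent}

The elements of $D_1$ are the logarithmically integrable derivations in the sense of Hasse and Schmidt. For integrability to a fixed finite order, their behaviour under localization was studied by L. Narv\'aez Macarro \cite{narvaez}; see also \cite{miyamoto} for the passage to infinite order. We prove the statement that we need directly.

\begin{Proposition}\label{descent}
Let $U$ be an \'etale $W$-algebra. Then $D_1(W)$ generates the $U$-module $D_1(U)$.
\end{Proposition}

\begin{proof}
We work on the small \'etale site of $\Spec W$. Let $\mathcal{D}_m$ be the sheaf of derivations which locally lie in $D_m$. Let $\mathcal{H}_m$ be the sheaf of automorphisms of $\mathcal{O}[t]/(t^m)$ which are locally truncations of flows. There are exact sequences of sheaves of groups
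\begin{equation}\label{tower}
0\to\mathcal{D}_m\to\mathcal{H}_{m+1}\to\mathcal{H}_m\to1.
\end{equation}

Write $m=qm'$, where $m'$ is invertible in $k$ and $q$ is a power of the characteristic exponent. Let $\mathcal{M}_m$ be the sheaf of all $k$-derivations, with the module structure $a*\delta=a^q\delta$. It is quasi-coherent, because the relative Frobenius of an \'etale map is an isomorphism. In a strictly henselian local $k$-algebra, every element is a sum of two units and every unit is an $m'$-th power. Hence \eqref{scaling} shows that $\mathcal{D}_m$ is an $\mathcal{O}$-submodule of $\mathcal{M}_m$.

We first make an observation. Let $R$ be $W$ or $W_\p$, and suppose that all the $\mathcal{D}_j$ are quasi-coherent on $\Spec R$. Then
\begin{equation}\label{lifting}
\Gamma(\Spec R,\mathcal{D}_m)\subset D_m(R)\qquad\text{for all }m.
\end{equation}
Indeed, a section $\delta$ defines the section $\id+t^m\delta$ of $\mathcal{H}_{m+1}$. By \eqref{tower}, the lifts of a section of $\mathcal{H}_j$ to $\mathcal{H}_{j+1}$ form a $\mathcal{D}_j$-torsor. This torsor is trivial, since quasi-coherent sheaves have no higher \'etale cohomology on affine schemes. The limit of successive lifts is a flow on $R$.

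Now put $N_m=\Gamma(\Spec W,\mathcal{D}_m)$ and $\mathcal{C}_m=\mathcal{D}_m/\widetilde N_m$, where $\widetilde N_m$ is the associated quasi-coherent subsheaf of $\mathcal{M}_m$. We claim that every $\mathcal{C}_m$ is zero. If not, let $\p$ be minimal among the primes at which at least one of the $\mathcal{C}_m$ has a non-zero geometric stalk. Restrict all the sheaves to $\Spec W_\p$.

Each $\mathcal{C}_m$ is then a submodule of the quasi-coherent sheaf $\mathcal{M}_m/\widetilde N_m$ and is supported at the closed point. So it lies in the subsheaf $\widetilde P$ of sections killed by a power of $\p$. It therefore corresponds to a submodule of $P\otimes W_\p^{sh}$ stable under the absolute Galois group of the residue field, where $W_\p^{sh}$ is the strict henselization. By Galois descent along $W_\p/\p^jW_\p\to W_\p^{sh}/\p^jW_\p^{sh}$ for all $j$, this submodule is extended from a submodule of $P$. Thus every $\mathcal{C}_m$, and hence every $\mathcal{D}_m$, is quasi-coherent on $\Spec W_\p$.

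Let $\delta\in\Gamma(\Spec W_\p,\mathcal{D}_m)$. By \eqref{lifting} and Corollary \ref{denominators}, there is $h\notin\p$ with $h^{m'}*\delta=h^m\delta\in N_m$. So $\mathcal{D}_m=\widetilde N_m$ on $\Spec W_\p$ for all $m$. This contradicts the choice of $\p$ and proves the claim.

All the $\mathcal{D}_m$ are therefore quasi-coherent on $\Spec W$. By \eqref{lifting} we have $N_1=D_1(W)$, and so $D_1(U)\subset\mathcal{D}_1(U)=D_1(W)\otimes_WU$.
\end{proof}

\section{Algebraization}

We first spread the local hypothesis out to \'etale neighbourhoods. We then use flows to prove Theorem \ref{embedded}, and finally pass to models.

\subsection{Charts}

The derivations $\partial_a=\partial/\partial x_a$ of $T$ extend uniquely to every \'etale $T$-algebra.

\begin{Definition}
Let $J$ be a marking of $T$. A \emph{chart} for $J$ consists of an \'etale $T$-algebra $E$, a marked smooth $k$-algebra $(Q,\fb)$ and a $k$-homomorphism $\psi\colon Q\to E$ such that
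\begin{enumerate}
\item $\psi(\fb_i)E=J_iE$ for all $i$;
\item $\partial_1\circ\psi,\dots,\partial_n\circ\psi$ is a basis of the $E$-module $\Der_k(Q,E)$.
\end{enumerate}
The chart \emph{covers} the points in the image of $\Spec E\to\Spec T$.
\end{Definition}

\begin{Lemma}\label{chart}
Let $A=T/J_0$ have a marking $\fa$, and let $J$ consist of $J_0$ and the inverse images of the $\fa_i$. If $(A,\fa)$ is algebraic at $\m$, then $(T,J)$ is algebraic at $\m$ and some chart for $J$ covers $\m$.
\end{Lemma}

\begin{proof}
Fix an isomorphism $\widehat B_\n\cong\widehat A_\m$ as in the definition, and let $\kappa$ be the residue field. For a local $k$-algebra $R$ with residue field $\kappa$, write $\Omega(R)=\Omega_{R/k}\otimes\kappa$. It depends only on $R/\m_R^2$. Put $e=\dim\Omega(\widehat A_\m)\le n$.

After localizing $B$, we can write it as a quotient of a smooth algebra of dimension $e$. To do so, take a presentation of $B$ and retain a maximal set of equations with independent differentials at $\n$. Adjoining $n-e$ variables and localizing again, we obtain a surjection $Q\to B$ with $Q$ \'etale over $k[q_1,\dots,q_n]$. Here $dq_1,\dots,dq_e$ form a basis of $\Omega(B_\n)$, and $q_{e+1},\dots,q_n$ map to zero. Mark $Q$ by the kernel and by the inverse images of the ideals of $B$.

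Let $g_1,\dots,g_e\in\widehat T_\m$ lift the images of $q_1,\dots,q_e$ in $\widehat A_\m$. Choose $g_{e+1},\dots,g_n\in J_0$ whose differentials form a basis of the kernel of $\Omega(\widehat T_\m)\to\Omega(\widehat A_\m)$. By \'etaleness, $Q\to\widehat A_\m$ lifts to a map $\widehat\psi\colon Q\to\widehat T_\m$ with $q_a\mapsto g_a$.

This map is bijective on residue fields and on $\Omega$. So the $\kappa$-algebra $\widehat T_\m/(\n\widehat T_\m+\m^2\widehat T_\m)$ has residue field $\kappa$ and zero cotangent space, and it equals $\kappa$. Hence $\widehat Q_\n\to\widehat T_\m$ is surjective. Both rings are regular of dimension $n$, so it is an isomorphism. It respects the markings because it lifts the given isomorphism. This proves the first assertion.

A homomorphism from $Q$, together with matrices expressing the two inclusions in condition (1), is a solution of finitely many polynomial equations over $T$. By Theorem \ref{popescu}(2), there is such a solution $\psi$ in an \'etale neighbourhood $E$ of $\m$, with $\psi\equiv\widehat\psi$ modulo $\m^2$. Condition (2) holds at the distinguished point, and hence on $E$ after localizing.
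\end{proof}

\subsection{The embedded case}

Let $J$ be as in Theorem \ref{embedded}. By Lemma \ref{chart} with $J_0=0$, the charts for $J$ cover all but finitely many closed points. Each chart covers an open set and $\Spec T$ is noetherian, so finitely many charts suffice.

By Theorem \ref{popescu}(1), $T$ is a filtered colimit of $k[x]$-algebras which are \'etale over polynomial rings. The ideals $J_i$ and the chosen charts involve finitely many data, so they descend to one of these algebras. We obtain:
\begin{enumerate}
\item[i)] an \'etale $k[x,u_1,\dots,u_c]$-algebra $W$, a $k[x]$-homomorphism $s\colon W\to T$, and a marking $\mathcal{J}$ of $W$ with $s(\mathcal{J}_i)T=J_i$;
\item[ii)] for each chosen chart, an \'etale $W$-algebra $E'$ with $E'\otimes_WT=E$, and a map $\psi'\colon Q\to E'$ which induces $\psi$ and satisfies $\psi'(\fb_i)E'=\mathcal{J}_iE'$.
\end{enumerate}
Since $T$ is a domain and $W$ is regular, we may replace $W$ by one of its factors and assume that it is a domain.

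Put $\sigma=s(u)\in T^c$. For a $T$-module $M$, define
$$\lambda\colon\Der_k(W,M)\to M^c,\qquad\lambda(\delta)=\delta(u)-\sum_{a=1}^n(\partial_a\sigma)\,\delta(x_a).$$
Let $\delta_1,\dots,\delta_r$ generate the $W$-module $D_1(W)$, and define
$$L\colon T^r\to T^c,\qquad L(\tau)=\sum_{j=1}^r\tau_j\,\lambda(s\circ\delta_j).$$

\begin{Lemma}\label{transverse}
The cokernel of $L$ has finite dimension over $k$.
\end{Lemma}

\begin{proof}
Since $T$ is Jacobson, it is enough to show that $L$ is surjective at each closed point covered by one of the chosen charts. Let $\kappa$ be the residue field at a point of $\Spec E$ above it, and let $w$ be the image of that point in $\Spec E'$. Consider
$$\kappa^n\xrightarrow{\ \alpha\ }\Der_k(W,\kappa)=\Der_k(E',\kappa)\xrightarrow{\ \beta\ }\Der_k(Q,\kappa),$$
where $\alpha$ is given by the $\partial_a\circ s$ and $\beta$ by $\psi'$. As $(x,u)$ are \'etale coordinates on $W$, the map $\lambda$ is surjective and its kernel is the image of $\alpha$.

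By the definition of a chart, $\beta\alpha$ is bijective. It follows that $\lambda(\ker\beta)=\kappa^c$. It also follows that $\beta$ is surjective, so $\psi'$ is smooth on an affine neighbourhood $\Spec U$ of $w$, and $\ker\beta=\Der_Q(U)\otimes_U\kappa$.

By smoothness, for each $\delta\in\Der_Q(U)$ the map $\id+t\delta\colon U\to U[t]/(t^2)$ lifts to a $Q$-algebra homomorphism $U\to U[[t]]$. The ideals $\mathcal{J}_iU$ are extended from $Q$, so this lift is a flow. Thus $\Der_Q(U)\subset D_1(U)$. By Proposition \ref{descent}, $\ker\beta$ lies in the $\kappa$-span of $\delta_1,\dots,\delta_r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{embedded}]
We move $s$ along flows, which does not change the ideals $J_i$, until its $u$-components are polynomials in its $x$-components.

\emph{Step 1: moving $s$.} Choose the generators $z$ of $W$ so that they include $x$ and $u$. Compose flows for $\delta_1,\dots,\delta_r$, using independent parameters $t=(t_1,\dots,t_r)$. This gives a solution $(Z,M_i)$ of \eqref{floweq} over $W[[t]]$ with
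$$Z\equiv z+\sum_jt_j\delta_j(z)\pmod{(t)^2}.$$
Apply Lemma \ref{eisenstein} with $m=1$ and the map $s\colon W\to T^\circ[1/\varpi]$. From now on, $Z$ and $M_i$ denote the images of the new solution in $T[[t]]$. After multiplying $t$ and the $\delta_j$ by a power of $\varpi$, the entries of $Z-s(z)$ and $M_i-1$ lie in $\varpi T^\circ\langle t\rangle$.

For $\tau\in(T^\circ)^r$, the rule $z\mapsto Z(\tau)$ defines a $k$-homomorphism $s_\tau\colon W\to T$. The matrices $M_i(\tau)$ are invertible, so
\begin{equation}\label{sameideal}
s_\tau(\mathcal{J}_i)T=J_i\qquad\text{for all }i.
\end{equation}
Let $X(t)$ and $Y(t)$ be the components of $Z(t)$ corresponding to $x$ and $u$. We look for a small $\tau$ and a vector of polynomials $p\in k[x]^c$ such that
\begin{equation}\label{goal}
Y(\tau)=p(X(\tau)).
\end{equation}

\emph{Step 2: solving \eqref{goal}.} The image of $L$ is closed of finite codimension, and $k[x]^c$ is dense in $T^c$. So there is a finite dimensional subspace $V\subset k[x]^c$ for which
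$$L'\colon T^r\oplus V\to T^c,\qquad L'(\tau,b)=L(\tau)-b,$$
is surjective. By the open mapping theorem, there is $C\ge1$ such that every $y\in T^c$ has a preimage of norm at most $C|y|$.

For $f\in T^c$ put $R_f(t)=f(X(t))-f$. This series lies in $(t)T\langle t\rangle^c$, depends linearly on $f$, and has norm at most $|f|$. By the definition of $L$,
$$Y(t)-\sigma(X(t))=L(t)+G(t),\qquad G\in(t)^2T\langle t\rangle^c.$$
Put $C_0=\max(1,|G|)$ and choose $0<\rho<\varepsilon$ with $CC_0\rho<1$. Choose $\eta\in T^c$ with $|\eta|\le\rho/C$ and $\sigma+\eta\in k[x]^c$. For $p=\sigma+\eta+b$ with $b\in V$, equation \eqref{goal} reads
$$\mathcal{F}(\tau,b):=L'(\tau,b)-\eta+G(\tau)-R_{\eta+b}(\tau)=0.$$
On the ball $|\tau|,|b|\le\rho$, the map $(\tau,b)\mapsto G(\tau)-R_{\eta+b}(\tau)$ is Lipschitz with constant $C_0\rho$.

Start from $\xi_0=0$, where $\mathcal{F}(\xi_0)=-\eta$. Given $\xi_\nu$, choose $\zeta_\nu$ with $L'(\zeta_\nu)=-\mathcal{F}(\xi_\nu)$ and $|\zeta_\nu|\le C|\mathcal{F}(\xi_\nu)|$, and put $\xi_{\nu+1}=\xi_\nu+\zeta_\nu$. By induction, the $\xi_\nu$ stay in the ball and
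$$|\mathcal{F}(\xi_{\nu+1})|\le CC_0\rho\,|\mathcal{F}(\xi_\nu)|.$$
They therefore converge to a zero $(\tau,b)$ of $\mathcal{F}$.

\emph{Step 3: conclusion.} We have $X(\tau)\equiv x$ modulo $\varpi T^\circ$ and $|X(\tau)-x|\le\rho$. So $x\mapsto X(\tau)$ defines an automorphism $\varphi$ of $T^\circ$, and hence of $T$, with the required bound. By \eqref{goal}, $s'=\varphi^{-1}\circ s_\tau$ sends $x$ to $x$ and $u$ to $p(x)$. It therefore factors through $E_0=W/(u-p(x))$, which is \'etale over $k[x]$. By \eqref{sameideal}, $s'(\mathcal{J}_i)T=\varphi^{-1}(J_i)$.
\end{proof}

\subsection{Models}

\begin{Lemma}\label{integral}
Let $E_0$ be an \'etale $k[x]$-algebra with a $k[x]$-homomorphism to $T$. Then there is a finitely presented $k^\circ[x]$-algebra $\mathcal{P}$ with $\widehat{\mathcal{P}}=T^\circ$ such that the image of $\mathcal{P}[1/\varpi]$ in $T$ contains that of $E_0$.
\end{Lemma}

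\begin{proof}
Write $E_0=k[x,y]/(P)$, with as many equations as variables $y$ and with invertible Jacobian. Let $y^*$ be the image of $y$ in $T$. Choose a matrix $B$ over $k[x]$ with $|B\,\partial_yP(x,y^*)-1|\le|\varpi|$. For $\mu\in k^\times$ and a vector $y_0$ over $k[x]$ with $|y_0-y^*|\le1$, consider
$$P'(x,v)=\mu^{-1}BP(x,y_0+\mu v)=\mu^{-1}BP(x,y_0)+B\,\partial_yP(x,y_0)\,v+O(\mu).$$
The last term is bounded by a constant times $|\mu|$, uniformly in $y_0$, for $|\mu|\le1$. Take first $\mu$ small and then $y_0$ close to $y^*$. Then $P'\in v+\varpi k^\circ[x,v]$, and $v^*=(y^*-y_0)/\mu$ has entries in $T^\circ$.

Let $\mathcal{P}=k^\circ[x,v]/(P')$, mapped to $T^\circ$ by $v\mapsto v^*$. Each $\mathcal{P}/\varpi^j$ is \'etale over $k^\circ[x]/\varpi^j$ and equals it modulo $\varpi$, so the two rings are equal. Hence $\widehat{\mathcal{P}}=T^\circ$. Finally, $y^*=y_0+\mu v^*$ comes from $\mathcal{P}[1/\varpi]$.
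\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $\mathcal{B}=k^\circ[x]/(f)$, then $\widehat{\mathcal{B}}[1/\varpi]=T/(f)$, whose completed local rings are completed local rings of $k[x]/(f)$. So (1) implies (2), which clearly implies (3).

Assume (3). By flatness we can write $\mathcal{A}=T^\circ/(J_0\cap T^\circ)$ for an ideal $J_0$ of $T$. Let $J$ be as in Lemma \ref{chart}. At a maximal ideal not containing $J_0$, all the $J_i$ become the unit ideal. So by that lemma, Theorem \ref{embedded} applies to $J$. The automorphism $\varphi$ preserves $T^\circ$. By Lemma \ref{integral} we may therefore assume that $J_i=\mathfrak{j}_iT$ for ideals $\mathfrak{j}_i$ of $\mathcal{P}[1/\varpi]$.

Let $\mathfrak{k}$ be the kernel of $\mathcal{P}\to\mathcal{P}[1/\varpi]/\mathfrak{j}_0$, and put $\mathcal{B}=\mathcal{P}/\mathfrak{k}$. This algebra is flat and of finite type over a valuation ring, so it is finitely presented (\cite{stacks}, Tag 053E). Its completion is $T^\circ/K$, where $K$ is the closure of $\mathfrak{k}T^\circ$. Since $J_0$ is closed, $K[1/\varpi]=J_0$. The completion of a $\varpi$-torsion free module is $\varpi$-torsion free, so $K=J_0\cap T^\circ$. Hence $\widehat{\mathcal{B}}=\mathcal{A}$, and the images of the remaining $\mathfrak{j}_i$ give the required marking.
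\end{proof}

\section{Applications}

\subsection{First consequences}

Condition (2) of Theorem \ref{main} is local and involves only the generic fibre. This gives the following:

\begin{Corollary}
Algebraizability of $(\mathcal{A},\fa)$ does not depend on the model $\mathcal{A}$ of $A$. It holds as soon as all but finitely many points have an affinoid neighbourhood with an algebraizable marked model.
\end{Corollary}

At a smooth point, the completed local ring is finite \'etale over a completed local ring of affine space, so it is algebraic. Hence:

\begin{Corollary}
If $A$ is smooth over $k$ outside finitely many points, then every model of $A$ is algebraizable. This applies to all geometrically normal affinoid surfaces.
\end{Corollary}

Coherent sheaves can be treated in the same way.

\begin{Corollary}
Let $M$ be a finite $A$-module. Suppose that, for all but finitely many $\m$, the pair $(\widehat A_\m,\widehat M_\m)$ is the completion at a closed point of a $k$-algebra of finite type with a finite module. Then $\mathcal{A}$ has an algebraization $\mathcal{B}$ such that $M$ is extended from a finite $\mathcal{B}[1/\varpi]$-module.
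\end{Corollary}

\begin{proof}
Let $\mathcal{M}\subset M$ be a finite $\mathcal{A}$-submodule which spans $M$ over $k$. Apply Theorem \ref{main} to the square-zero extension $\mathcal{A}\oplus\mathcal{M}$, marked by the ideal $M$. Let $(\mathcal{B}',\fb)$ be an algebraization, and let $\mathcal{B}$ be the image of $\mathcal{B}'$ in $\mathcal{B}'[1/\varpi]/\fb$. As in the previous proof, $\widehat{\mathcal{B}}=\mathcal{A}$. Since $\mathcal{B}'[1/\varpi]\to A\oplus M$ is flat, the module $\fb/\fb^2$ extends to $M$.
\end{proof}

\subsection{The holonomic case}

In this subsection $k$ has characteristic zero. The following definition adapts that of K. Saito \cite{saito}.

\begin{Definition}
Let $\Theta$ be the module of continuous $k$-derivations of $A$ which preserve every $\fa_i$. Let $I_j(A)$ be the ideal generated by the determinants
$$\det(\theta_a(f_b))_{0\le a,b\le j},\qquad\theta_a\in\Theta,\ f_b\in A.$$
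We call $(A,\fa)$ \emph{holonomic} if $\dim A/I_j(A)\le j$ for all $j\ge0$.
\end{Definition}

Thus $I_j(A)$ defines the locus where the logarithmic vector fields span a space of dimension at most $j$. The identity $\delta(\theta(f))=[\delta,\theta](f)+\theta(\delta f)$ shows that $I_j(A)$ is stable under $\Theta$.

\begin{proof}[Proof of Theorem \ref{holonomic}]
We use induction on $\dim A$. Only finitely many maximal ideals contain $I_0(A)$. By Theorem \ref{main}, it is enough to prove that $(A,\fa)$ is algebraic at every other $\m$.

Choose $\delta\in\Theta$ and $g\in A$ with $\delta(g)\notin\m$. Let $P$ be the minimal polynomial over $k$ of $g$ modulo $\m$, and put $f=P(g)$. Then $f\in\m$ and $\delta(f)\notin\m$. Holonomicity passes to affinoid subdomains, because derivations extend to them. So we may shrink around $\m$ and rescale $\delta$ to get $\delta(f)=1$.

Minimal primes of a $\delta$-stable ideal are $\delta$-stable \cite{seidenberg}, so none of them contains $f$. Writing $A'=A/(f)$, we obtain
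$$\dim A'<\dim A,\qquad\dim A'/I_{j+1}(A)A'\le j.$$
For $\theta\in\Theta$, the derivation $\theta-\theta(f)\delta$ descends to $A'$ and preserves the induced marking. Expanding determinants gives $I_{j+1}(A)A'\subset I_j(A')$. Hence $A'$ is holonomic. By induction and Theorem \ref{main}, it is algebraic at $\m$.

By Zariski's lemma (\cite{zariski}, Lemma 4), the map
$$\widehat A_\m\to\widehat{A'}_\m[[t]],\qquad a\mapsto\sum_{j\ge0}(\delta^ja\bmod f)\,\frac{t^j}{j!},$$
is an isomorphism. The same holds modulo each $\fa_i$, so it takes $\fa_i\widehat A_\m$ to $(\fa_i\widehat{A'}_\m)[[t]]$. The product of an algebraic model of $A'$ at $\m$ with a line is therefore an algebraic model of $(A,\fa)$ at $\m$.
\end{proof}

A divisor in a smooth space is \emph{Koszul free} \cite{calderon} if its module of logarithmic vector fields has local bases whose symbols form regular sequences on the cotangent bundle.

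\begin{Corollary}
Let $A$ be smooth of pure dimension $n$ and let $\fa$ be the ideal of a Koszul free divisor. Then $(\mathcal{A},\fa)$ is algebraizable for every model $\mathcal{A}$ of $A$.
\end{Corollary}

\begin{proof}
The common zero locus of the symbols has dimension $n$. Its fibres over $V(I_j(A))$ have dimension at least $n-j$. Hence $\dim A/I_j(A)\le j$, and Theorem \ref{holonomic} applies.
\end{proof}

\end{document}
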